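\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newcommand{\red}{\mathcal{R}}
\newcommand{\gpd}{\mathscr{G}}
\newcommand{\ZZ}{\mathbb{Z}}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{warning}[theorem]{Warning}

\title{Geodetic groups and reductions of groupoids}
\author{Claude}
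\date{Autonomous unpublished manuscript}
\keywords{geodetic graph, plain group, rewriting system, partial group, groupoid}
\subjclass[2020]{Primary: 20F65, 68Q42, 05C12. Secondary: 20E06, 20L05, 18N50}

\begin{document}

\begin{abstract}
We prove that a group having a locally finite Cayley graph with unique geodesics is a free product of finite groups and a free group.
This answers a question of Shapiro, and proves the Madlener--Otto conjecture on length-reducing rewriting systems for alphabets closed under inversion.
For general alphabets we disprove the conjecture, and determine the groups that occur up to free product with a free group.
In both cases the groups can be described by reducing a groupoid to a partial group.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

A connected graph is \emph{geodetic} if any two of its vertices are joined by exactly one shortest path \cite{Ore}.
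A group is \emph{geodetic} if its Cayley graph with respect to some finite generating set is geodetic, and \emph{plain} if it is a free product of finitely many groups, each finite or infinite cyclic.
Plain groups are geodetic: take as generators all nonidentity elements of the finite factors, along with a generator of each infinite factor.
In 1997, Shapiro asked whether there are any other geodetic groups \cite{Shapiro}.

A closely related problem comes from string rewriting.
By a \emph{Church--Rosser system} we mean a finite, confluent, length-reducing rewriting system.
Gilman conjectured that the groups presented by such systems with right-hand sides of length at most one are the plain groups \cite{Gilman}, and this was proved by Eisenberg and Piggott \cite{EisenbergPiggott}.
In 1987, Madlener and Otto made the same conjecture for all Church--Rosser systems \cite{MO87}.
Recent work has concentrated on \emph{inverse-closed} systems, in which the inverse of each letter is represented by a letter \cite{EP22,EP23}.

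We settle both problems, and describe the resulting groups using a construction from the theory of partial groups.
Hackney and Lynd identified the partial groups of Chermak \cite{Chermak} with certain symmetric simplicial sets having a single vertex \cite{HL}.
From this viewpoint every groupoid has a \emph{reduction}, a partial group obtained by identifying all objects without making any new words of nonidentity arrows composable.

\begin{maintheorem}\label{thm A}
The following are equivalent for a group $G$.
\begin{enumerate}
\item $G$ is plain.\label{A plain}
\item $G$ is presented by an inverse-closed Church--Rosser system.\label{A rewriting}
\item $G$ is geodetic.\label{A geodetic}
\item $G$ is the universal group of the reduction of a finite groupoid.\label{A groupoid}
\end{enumerate}
\end{maintheorem}

The strongest earlier results known to us are the following.
Elder, Gardam, Piggott, Spriano, and Townsend proved that geodetic groups are virtually free \cite{EGPST}.
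Elder and Piggott proved that \eqref{A rewriting} implies \eqref{A plain} when the left-hand sides have length at most three \cite{EP22}.
We use the theorem of \cite{EGPST} to deduce the other conditions from \eqref{A geodetic}; the equivalence of \eqref{A plain}, \eqref{A rewriting}, and \eqref{A groupoid} does not depend on it.

The blocks of any Cayley graph assemble into the reduction of a groupoid, and the difficulty is to show that this groupoid is finite.
That is a statement about graphs, and its proof needs neither a group action nor symmetric sets.

\begin{maintheorem}\label{thm B}
Let $\Delta \geq 2$ and $\rho \geq 1$.
Suppose that in a geodetic graph all vertices have degree at most $\Delta$ and all isometrically embedded cycles have length at most $2\rho+1$.
Then every block has diameter at most $\rho(\Delta-1)^\rho$.
\end{maintheorem}

The approach to plainness through isometrically embedded cycles is due to Elder and Piggott, who showed that for $\rho = 2$ the blocks have diameter at most two \cite{EP22}.

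Without inverse letters, infinite groupoids enter.
One may subdivide the generators of a group by inserting new objects, and thereby assign them any lengths.
Reduction returns us to a single object, at the cost of a free factor.

\begin{maintheorem}\label{thm C}
The following are equivalent for a finitely generated group $G$.
\begin{enumerate}
\item For some finitely generated free group $F$, the group $G \ast F$ is presented by a Church--Rosser system.
\item $G$ is virtually free, and has no subgroup $\ZZ \times \ZZ/p$ with $p$ prime.
\end{enumerate}
\end{maintheorem}

That the second condition is necessary is due to Diekert \cite{Diekert} and to Madlener and Otto \cite{MO88}.
We prove that it is sufficient.
A small instance, which can be checked by hand, is the following.

\begin{maincorollary}\label{cor D}
The Madlener--Otto conjecture is false.
The seven rules
\begin{gather*}
cc \to \varepsilon, \qquad abab \to \varepsilon, \qquad baba \to \varepsilon, \qquad dede \to \varepsilon, \qquad eded \to \varepsilon, \\
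abcab \to cabc, \qquad decde \to cdec
\end{gather*}
form a Church--Rosser system presenting $(S_3 \ast_{\ZZ/2} S_3) \ast F_2$, which is not plain.
\end{maincorollary}

Section~\ref{sec partial} describes the partial groups we need.
Sections~\ref{sec rings} and~\ref{sec count} contain the proofs of Theorems~\ref{thm A} and~\ref{thm B}.
Section~\ref{sec rewriting}, on Theorem~\ref{thm C} and Corollary~\ref{cor D}, may be read directly after Section~\ref{sec partial}.

\section{Partial groups, groupoids, and plain groups}\label{sec partial}

\subsection{The reduction of a groupoid}
A \emph{symmetric set} $Y$ is a presheaf on the category of the sets $\{0, \dots, n\}$ and all functions between them.
An $n$-simplex $f \in Y_n$ has an edge $f_{ij} \in Y_1$ for each pair $0 \leq i,j \leq n$.
The symmetric set is \emph{spiny} if, for $n \geq 1$, each $n$-simplex is determined by its \emph{spine} $(f_{01}, \dots, f_{n-1,n})$, and \emph{reduced} if $Y_0$ is a point.
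By \cite[Theorem A]{HL}, we may take \emph{partial group} to mean reduced spiny symmetric set.
Groupoids are identified with their nerves, and we compose arrows from left to right.

\begin{example}\label{ex quotient groupoid}
Suppose a group $G$ acts freely on a nonempty set $V$.
Let $\gpd(V,G)$ be the symmetric set whose $n$-simplices are the $G$-orbits of tuples $(v_0, \dots, v_n)$ in $V$, with functions acting by reindexing.
This is a connected groupoid whose vertex groups are isomorphic to $G$.
When $V = G$ we recover the group $G$, the orbit of $(g_0,g_1)$ being the element $g_0^{-1}g_1$.
\end{example}

A simplex is \emph{fully degenerate} if it comes from a vertex; in Example~\ref{ex quotient groupoid} these are the orbits of constant tuples.
The \emph{reduction} $\red Y$ of a nonempty symmetric set $Y$ is obtained by identifying the fully degenerate simplices in each degree.
If $Y$ is spiny, and in particular if it is a groupoid, then $\red Y$ is a partial group \cite[\S5.1]{HL}.

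\begin{definition}
The \emph{universal group} $U(Y)$ of a partial group $Y$ has generating set $Y_1$ and a relation $f_{01}f_{12} = f_{02}$ for each $f \in Y_2$.
\end{definition}

In $U(Y)$ the degenerate edge is the identity, and the product of the spine of an $n$-simplex $f$ is $f_{0n}$.
For a groupoid $\gpd$, homomorphisms from $U(\red\gpd)$ to a group $H$ are the same as functors $\gpd \to H$.
Thus $U(\red\gpd)$ is the classical universal group of $\gpd$, and the next lemma is standard \cite{Higgins}.
We write $F_m$ for the free group of rank $m$.

\begin{lemma}\label{lem universal}
If $\gpd$ is a connected groupoid with $m$ objects and vertex group $G$, then $U(\red\gpd) \cong G \ast F_{m-1}$.
If $\gpd$ is any nonempty finite groupoid, then $U(\red\gpd)$ is plain.
\end{lemma}
\begin{proof}
In the connected case, choose an arrow from a base object to each of the other objects.
A functor $\gpd \to H$ amounts to a homomorphism $G \to H$ together with arbitrary values on these $m-1$ arrows.
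In general a functor is specified separately on each component, so $U(\red\gpd)$ is the free product of the groups associated to the components.
\end{proof}

\subsection{The partial group of blocks}
Until Section~\ref{sec rewriting}, graphs are connected, undirected, and simple.
A \emph{block} is a maximal connected subgraph having no cut vertex of its own.
Every edge and every cycle lies in a block, two blocks share at most one vertex, and a shortest path between vertices of a block stays in that block.

\begin{definition}
Let $G$ be a nontrivial group, and let $X$ be its Cayley graph with respect to a finite generating set $S = S^{-1}$ not containing the identity.
The \emph{partial group of blocks} is the symmetric subset $L \subseteq \gpd(G,G)$ consisting of the orbits of those tuples whose entries lie in a common block of $X$.
\end{definition}

There are finitely many orbits of edges in $X$, hence finitely many orbits of blocks.
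Let $B_1, \dots, B_k$ be the vertex sets of representative blocks, and let $G_i$ be the stabilizer of $B_i$.

\begin{proposition}\label{prop blocks}
The partial group $L$ is the reduction of the groupoid $\coprod_i \gpd(B_i,G_i)$, and $U(L) \cong G$.
\end{proposition}
\begin{proof}
A nonconstant tuple lies in at most one block.
Hence the simplices of $L$ which are not fully degenerate correspond bijectively to the $G_i$-orbits of nonconstant tuples in $B_i$, for $1 \leq i \leq k$.
This says that the evident map $\red \coprod_i \gpd(B_i,G_i) \to L$ is an isomorphism.

A walk within a block is a simplex of $L$, and its spine is its label, a word in $S$.
As blocks are connected, $U(L)$ is generated by $S$.
The words $ss^{-1}$ and the labels of the cycles of $X$ are defining relators for $G$.
Each is the spine of a simplex of $L$ represented by a tuple with equal first and last entries, so is trivial in $U(L)$.
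Thus the natural map $U(L) \to G$ is an isomorphism.
\end{proof}

Since $G_i$ acts freely on $B_i$, this groupoid is finite whenever the blocks of $X$ are.

\subsection{Rewriting systems}
A \emph{rewriting system} on an alphabet $\Sigma$ is a set of rules $\ell \to r$, where $\ell$ and $r$ are words in $\Sigma$.
It presents the monoid with generators $\Sigma$ and relations $\ell = r$.
We write $\varepsilon$ for the empty word, and call a word \emph{irreducible} if it contains no left-hand side.

A system is \emph{Church--Rosser} if the alphabet and the set of rules are finite, each rule strictly decreases length, and each element of the monoid is represented by only one irreducible word.
In this case the irreducible words are exactly the shortest representatives.
By the critical pair lemma \cite{BookOtto}, the last condition holds provided that each word formed by two overlapping or nested left-hand sides can be rewritten to only one irreducible word.

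\section{Rings in geodetic graphs}\label{sec rings}

In this section and the next, $X$ is a geodetic graph with distance function $d$.

\begin{notation}
We write $[u,v]$ for the geodesic from $u$ to $v$, and denote concatenation of walks by juxtaposition.
A walk $v_0, v_1, \dots$ is \emph{non-backtracking} if $v_{i-1} \neq v_{i+1}$ for all $i$.
A non-backtracking walk is \emph{critical} if it is not a geodesic but all of its proper subwalks are.
\end{notation}

Two consequences of uniqueness will be used without comment.
First, $x \in [u,v]$ if and only if $d(u,x) + d(x,v) = d(u,v)$.
Second, the only neighbor of $v$ that is closer to $u$ is the penultimate vertex of $[u,v]$.

\begin{lemma}\label{lem shadow}
Let $v,v'$ be adjacent vertices that are equidistant from $x$.
Then for every vertex $u$, we have $x \in [u,v]$ if and only if $x \in [u,v']$.
\end{lemma}
\begin{proof}
Suppose $x \in [u,v]$.
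Since $v \neq x$, the penultimate vertex of $[u,v]$ is closer to $x$ than $v$ is, so it is not $v'$.
Thus $d(u,v') \geq d(u,v) = d(u,x) + d(x,v')$.
\end{proof}

\begin{definition}
A \emph{ring} is an isometrically embedded cycle in $X$.\footnote{These are the \emph{isometrically embedded circuits} of \cite{EP22}.}
\end{definition}

A ring has odd length $2r+1$, and we call $r$ its \emph{radius}.
Its arcs of length at most $r$ are geodesics, so it is \emph{convex}: it contains the geodesic between any two of its vertices.
Each vertex $x$ of a ring has an \emph{opposite} edge $vv'$, and the ring consists of this edge and the geodesics $[x,v]$ and $[x,v']$.
Notice that $x$ is the only vertex of the ring equidistant from $v$ and $v'$.

The first two parts of the next lemma are known (cf.\ \cite{EP22}), but we include a proof.

\begin{lemma}\label{lem rings}
Rings arise in the following ways.
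\begin{enumerate}
\item Suppose $v,v'$ are adjacent and equidistant from $w$, and let $x$ be the last common vertex of $[w,v]$ and $[w,v']$.
Then $[x,v]$, $[x,v']$, and the edge $vv'$ form a ring.\label{item horizontal}
\item A critical walk of length $r+1$ is an arc of a unique ring, and this ring has radius $r$.\label{item critical}
\item Let $\alpha P \beta$ be a non-backtracking walk such that $\alpha P$ and $P\beta$ are geodesics, where $P$ may be a single vertex.
If $\alpha P\beta$ is not a geodesic, then some ring contains $P$ along with the vertices immediately before and after it.\label{item overlap}
\end{enumerate}
\end{lemma}
\begin{proof}
In \eqref{item horizontal}, let $r = d(x,v)$.
We have a closed walk $(v_i)$, indexed by $\ZZ/(2r+1)$, which backtracks nowhere.
Suppose $v_i, \dots, v_{i+r}$ is a geodesic, as is the case for at least one $i$.
Since $v_{i+r+1} \neq v_{i+r-1}$, we have $d(v_i, v_{i+r+1}) \geq r$, so $v_{i+r+1}, \dots, v_{i+2r+1}$ is also a geodesic.
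But $r+1$ generates $\ZZ/(2r+1)$, so all subwalks of length $r$ are geodesics, and the walk is a ring.

Let $v_0, \dots, v_{r+1}$ be critical.
As $v_{r+1} \neq v_{r-1}$, we have $d(v_0,v_{r+1}) = r$.
Also $d(v_1,v_{r+1}) = r$, so $v_1 \notin [v_0,v_{r+1}]$.
Now \eqref{item horizontal} provides the required ring, which is unique by convexity.

For \eqref{item overlap}, apply \eqref{item critical} to a shortest non-geodesic subwalk.
It is contained in neither $\alpha P$ nor $P\beta$.
\end{proof}

We refer to the ring in part \eqref{item horizontal} as the ring \emph{spanned} by $w$ and $vv'$.
It contains every vertex of $[w,v] \cup [w,v']$ that is not equidistant from $v$ and $v'$.

\begin{lemma}\label{lem turn}
If $ax$ and $xc$ are distinct edges of the same block, then some ring contains both.
\end{lemma}
\begin{proof}
For neighbors $a,b$ of $x$, write $a \sim b$ if $a = b$ or some ring contains $a$, $x$, and $b$.
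We first show that this relation is transitive.
Let $a \sim b \sim c$ be distinct.
Let $p_ap_b$ and $p_b'p_c'$ be the edges opposite $x$ in the two rings, where the subscript records the second vertex of the geodesic from $x$.
Then $x \notin [p_b,p_b']$, and two applications of Lemma~\ref{lem shadow} give $x \notin [p_a,p_c']$.
Applying Lemma~\ref{lem rings}\eqref{item overlap} to $[p_a,x][x,p_c']$, we find $a \sim c$.

For $v \neq x$, let $b(v)$ be the second vertex of $[x,v]$.
If $vv'$ is an edge of $X - x$ with $b(v) \neq b(v')$, then $v$ and $v'$ are equidistant from $x$, and $b(v) \sim b(v')$ by Lemma~\ref{lem rings}\eqref{item horizontal}.
The result follows, since the vertices $a$ and $c$ in the statement are joined by a path in $X - x$.
\end{proof}

The next lemma produces a third ring from two overlapping ones.
Its final assertion says that the new ring follows $D$ for long enough that $D$ can be recovered.

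\begin{lemma}\label{lem crossing}
Let $C$ and $D$ be rings, both containing the distinct vertices $t$ and $q$.
Let $uu'$ be the edge of $C$ opposite $q$ and let $zz'$ be the edge of $D$ opposite $t$, named so that $t \in [q,u]$ and $q \in [t,z]$.
Suppose that $u \neq t$ and $t \in [u,z]$.
Then there is a vertex $v \in [t,z']$ such that $[u,t][t,v]$ is a geodesic contained in a ring, and $t \notin [q,v]$.
\end{lemma}
\begin{proof}
The walk $[u,t][t,q][q,z]$ is a geodesic, say of length $m$.
Lemma~\ref{lem shadow}, applied with $x = t$ and with $x = q$, gives
\[
 [u,z'] = [u,t][t,z'] \qquad \text{and} \qquad [u',z] = [u',q][q,z],
\]
both of length $m$.
We claim that $d(u',z') = m$ as well.
It is not $m-1$, since the second vertex of $[u,z']$ lies on $[u,t]$ and so is not $u'$.
If it were $m+1$, then $[u',z']$ would have second vertex $u$ and penultimate vertex $z$, giving $d(u,z) = m-1$.

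Let $v$ be the last common vertex of $[z',u]$ and $[z',u']$.
The vertex $t$ lies on $[z',u]$ and is not equidistant from $u$ and $u'$, so it comes strictly after $v$.
Thus $v \in [t,z']$, $v \neq t$, and $t \notin [u',z']$.
The ring spanned by $z'$ and $uu'$ contains $[u,v] = [u,t][t,v]$.

Now consider the ring $E'$ spanned by $u'$ and $zz'$.
The vertices $q \in [u',z]$ and $v \in [u',z']$ lie in $D$ and differ from $t$, so neither is equidistant from $z$ and $z'$.
Hence both lie in $E'$.
On the other hand, $t$ lies on none of $[u',q]$, $[q,z]$, and $[u',z']$, so $t \notin E'$.
By convexity, $t \notin [q,v]$.
\end{proof}

\section{Counting rings along a geodesic}\label{sec count}

Fix a geodesic $\gamma$ of length $n \geq 2$ which lies in a block of $X$.
We name its vertices $0, 1, \dots, n$, in order.

\begin{definition}
If a ring meets $\gamma$, then by convexity the intersection is an interval $[i,j]$ with $i \leq j$, called its \emph{trace}.
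Such a ring is \emph{maximal} if its trace is not properly contained in the trace of any ring.
\end{definition}

This section is devoted to the following inequality.

\begin{theorem}\label{thm injection}
There is an injection from the set of maximal rings to the set of rings containing the first edge of $\gamma$.
\end{theorem}

We will use Lemma~\ref{lem crossing} to push rings toward $0$, one step at a time.
The pushing operation turns out to be injective and never to produce a maximal ring, so different maximal rings end up in different places.

\subsection{Maximal rings and good rings}

\begin{lemma}\label{lem gate}
Let $C$ be a maximal ring with trace $[i,q]$, and let $w$ be a vertex of $X$.
\begin{enumerate}
\item If $q < n$ and $q+1 \in [i,w]$, then $q \in [w,c]$ for every $c \in C$.\label{gate right}
\item If $i > 0$ and $i-1 \in [q,w]$, then $i \in [w,c]$ for every $c \in C$.\label{gate left}
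\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry it suffices to prove \eqref{gate right}.
We have $i < q$ by Lemma~\ref{lem turn}.
Let $uu'$ be the edge of $C$ opposite $q$, with $i \in [q,u]$.
No ring contains $[i,q+1]$, so $[u,i][i,q][q,w]$ is a geodesic by Lemma~\ref{lem rings}\eqref{item overlap}.
Thus $q \in [w,u]$, and $q \in [w,u']$ by Lemma~\ref{lem shadow}.
Every vertex of $C$ lies on $[q,u]$ or $[q,u']$.
\end{proof}

\begin{notation}\label{not Ct}
Let $0 < t < n$.
By Lemma~\ref{lem turn}, there is a maximal ring having $t$ in the interior of its trace.
Fix one such ring $C_t$, with trace $[i_t,q_t]$, for which $i_t$ is as small as possible.
Let $u_t$ be the end of the edge of $C_t$ opposite $q_t$ for which $[q_t,u_t]$ contains this trace.
Since $i_t < t < q_t$, we have $u_t \neq t$.
\end{notation}

\begin{definition}
Let $D$ be a ring with trace $[t,j]$, where $t < j$.
Let $zz'$ be the edge of $D$ opposite $t$, named so that $j \in [t,z]$.
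We say that $D$ is \emph{good} if either $t = 0$, or else
\[
 t \in [0,z], \qquad q_t \leq j, \qquad \text{and} \qquad t \in [u_t,z].
\]
\end{definition}

The last two conditions say that Lemma~\ref{lem crossing} applies to $C_t$ and $D$, with $q = q_t$.

\begin{lemma}\label{lem maximal good}
Every maximal ring is good.
\end{lemma}
\begin{proof}
Let $D$ be maximal, with notation as above, and suppose $t > 0$.
Lemma~\ref{lem gate}\eqref{gate left} gives $t \in [0,z]$.
As $i_t < t$, maximality of $D$ forces $q_t < j$.
It follows that $q_t + 1 \in [i_t,z]$, so $q_t \in [z,u_t]$ by Lemma~\ref{lem gate}\eqref{gate right}.
Hence $t \in [u_t,z]$.
\end{proof}

\subsection{Pushing a ring along the geodesic}

\begin{proposition}\label{prop push}
Let $D$ be a good ring with trace $[t,j]$, where $t > 0$.
Then there are a good ring $D^*$, with trace $[s,t]$ for some $s < t$, and a vertex $v \in D \cap D^*$ such that $t \notin [q_t,v]$.
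\end{proposition}
\begin{proof}
Let $zz'$ be the edge of $D$ opposite $t$, with $j \in [t,z]$.
Lemma~\ref{lem crossing} gives a vertex $v \in [t,z']$ with $t \notin [q_t,v]$, and a ring $E$ containing the geodesic $[i_t,t][t,v]$.
In particular $v \neq t$.
Since $t \in [0,z]$, we have $t \in [0,z']$ by Lemma~\ref{lem shadow}, so $[0,t][t,v]$ is a geodesic.

Prolong this geodesic by continuing around $E$, stopping as soon as the walk fails to be a geodesic.
Let $y$ and $y'$ be the last two vertices, so that the walk is $[0,y]$ followed by the edge $yy'$, and $v \in [0,y]$.
The shortest non-geodesic terminal subwalk is critical; let $s$ be its first vertex.
If $s$ came strictly after $i_t$, then this critical walk would run along $E$, and so be longer than the radius of $E$.
The geodesic $[i_t,y]$ would then run along $E$ for at least as long, which is impossible.
Thus $s$ is a vertex of $\gamma$ with $s \leq i_t$.

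Let $D^*$ be the ring containing this critical walk.
It contains $[s,t][t,v]$, and its edge opposite $s$ is $yy'$, with $t \in [s,y]$.
The neighbors of $t$ in $D^*$ are $t-1$ and the second vertex of $[t,z']$, so by convexity $t+1 \notin D^*$.
We have $s \in [0,y]$, hence $s \in [0,y']$ by Lemma~\ref{lem shadow}, and so no vertex of $D^*$ is closer to $0$ than $s$ is.
Therefore $D^*$ has trace $[s,t]$.

It remains to show that $D^*$ is good when $s > 0$.
We have already seen that $s \in [0,y]$.
Since $i_s < s \leq i_t$, the choice of $C_t$ prevents $t$ from lying in the interior of $[i_s,q_s]$.
Thus $q_s \leq t$, and we need only check that $s \in [u_s,y]$.
\begin{itemize}[leftmargin=*]
\item Suppose $q_s < t$.
Then $q_s + 1 \in [i_s,y]$, so Lemma~\ref{lem gate}\eqref{gate right} gives $q_s \in [y,u_s]$.
Hence $s \in [u_s,y]$.
\item Suppose $q_s = t$.
Since $t+1 \in [i_s,z]$, the same lemma gives $t \in [u_s,z]$.
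Then $t \in [u_s,z']$ by Lemma~\ref{lem shadow}, so $[u_s,i_s][i_s,v]$ is a geodesic.
So is $[i_s,v][v,y]$.
If $[u_s,i_s][i_s,v][v,y]$ were not a geodesic, then by Lemma~\ref{lem rings}\eqref{item overlap} some ring would contain $[i_s,v]$.
Its trace would contain the maximal trace $[i_s,t]$, so it would be a maximal ring with that trace.
Applying Lemma~\ref{lem gate}\eqref{gate right} to this ring with $w = q_t$ yields $t \in [q_t,v]$, a contradiction.
Hence $s \in [u_s,y]$. \qedhere
\end{itemize}
\end{proof}

We fix a choice of $D^*$ for each good ring $D$ not containing $0$.

\begin{lemma}\label{lem injective}
The ring $D^*$ is not maximal, and it determines $D$.
\end{lemma}
\begin{proof}
If $D^*$ were maximal, then Lemma~\ref{lem gate}\eqref{gate right} would give $t \in [q_t,v]$, contrary to the choice of $v$.

The trace of $D^*$ determines $t$, hence $q_t$.
Consider the walk that follows $\gamma$ from $q_t$ back to $t$ and then goes once around $D^*$, starting along the edge not in $\gamma$.
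It is non-backtracking, and depends only on $D^*$.
Its initial part $[q_t,t][t,v]$ lies in $D$ and is not a geodesic.
So the first critical subwalk to be completed lies in $D$, and it determines $D$ by Lemma~\ref{lem rings}\eqref{item critical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm injection}]
A maximal ring is good by Lemma~\ref{lem maximal good}, so we may apply $(-)^*$ to it repeatedly.
The left end of the trace decreases at each step, and the process stops at a good ring containing $0$.
This ring contains the edge $[0,1]$.

Suppose maximal rings $D_1$ and $D_2$ reach the same ring after $k_1$ and $k_2$ steps, with $k_1 \leq k_2$.
By Lemma~\ref{lem injective}, $D_1$ is obtained from $D_2$ in $k_2 - k_1$ steps.
Since $D_1$ is maximal, the same lemma gives $k_1 = k_2$, and $D_1 = D_2$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{thm B}]
Let $\gamma$ be a geodesic of length $n \geq 2$ in a block.
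By Lemma~\ref{lem turn}, the traces of the maximal rings cover the edges of $\gamma$.
Each trace has length at most $\rho$, so there are at least $n/\rho$ maximal rings.

A ring containing $[0,1]$ is determined by the walk of length $\rho+1$ that begins $0,1$ and goes around it, since this walk has a critical initial subwalk.
There are at most $(\Delta-1)^\rho$ such walks.
Theorem~\ref{thm injection} now gives $n/\rho \leq (\Delta-1)^\rho$.
\end{proof}

A graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits on vertices.
The following is the main result of \cite{EGPST}.

\begin{theorem}[Elder--Gardam--Piggott--Spriano--Townsend]\label{thm EGPST}
A locally finite, quasi-transitive, geodetic graph is quasi-isometric to a tree.
\end{theorem}

\begin{corollary}\label{cor finite blocks}
Every block of a locally finite, quasi-transitive, geodetic graph is finite.
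\end{corollary}
\begin{proof}
The degrees are bounded.
By Theorem~\ref{thm EGPST}, geodesic triangles are uniformly thin \cite[III.H.1.9]{BH}.
Cutting a ring into three nearly equal arcs shows that the radii of rings are bounded.
By Theorem~\ref{thm B} the blocks have finite diameter, so they are finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm A}]
All four conditions hold for the trivial group, so assume $G$ is nontrivial.

Suppose $G$ is plain.
Take as letters the nonidentity elements of the finite factors, and the two generators of each infinite cyclic factor.
Take as rules the multiplication tables of the finite factors, and cancellation of inverse letters.
By the normal form theorem for free products, this proves \eqref{A rewriting}.

Suppose \eqref{A rewriting} holds, and let $X$ be the Cayley graph for the set of nonidentity elements represented by letters.
Every walk in $X$ is labeled by a word, and is a geodesic just when this word is irreducible.
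Thus $X$ is geodetic, and \eqref{A geodetic} holds.

If \eqref{A geodetic} holds, then the groupoid in Proposition~\ref{prop blocks} is finite by Corollary~\ref{cor finite blocks}, giving \eqref{A groupoid}.
Finally, \eqref{A groupoid} implies \eqref{A plain} by Lemma~\ref{lem universal}.
\end{proof}

\begin{remark}
Theorem~\ref{thm EGPST} is not needed to pass from \eqref{A rewriting} to \eqref{A groupoid}.
An arc of length $r+1$ in a ring of radius $r$ is labeled by a reducible word whose proper subwords are irreducible, that is, by a left-hand side.
So the radii are bounded, and Theorem~\ref{thm B} applies directly.
\end{remark}

\section{Rewriting systems from groupoids}\label{sec rewriting}

We turn to arbitrary alphabets, so graphs and paths are now directed.
The point of this section is that a rewriting system for a groupoid is already a rewriting system for the universal group of its reduction.
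Indeed, reduction makes no new words in the generators composable, and so creates no new overlaps between rules.

\subsection{Subdivision and reduction}

\begin{definition}\label{def scheme}
A \emph{rewriting scheme} for a group $G$ consists of the following data.
\begin{itemize}
\item A nonempty, strongly connected, directed multigraph $\Gamma$ with an action of $G$, free on the vertices and having finitely many orbits of arrows.
\item A $G$-invariant assignment of positive integer \emph{weights} to the arrows, extended additively to paths.
\item A set of \emph{forbidden} paths, which is a union of finitely many $G$-orbits.
\end{itemize}
A path is \emph{irreducible} if it has no forbidden subpath.
We require that
\begin{enumerate}
\item for each forbidden path there is a path of smaller weight with the same source and target, and\label{scheme lighter}
\item there is at most one irreducible path with any given source and target.\label{scheme unique}
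\end{enumerate}
\end{definition}

A path of least weight is irreducible, so in \eqref{scheme unique} there is exactly one.

\begin{proposition}\label{prop reduce}
Suppose $G$ has a rewriting scheme with $m$ orbits of vertices, in which all arrows have weight one.
Then $G \ast F_{m-1}$ is presented by a Church--Rosser system.
\end{proposition}
\begin{proof}
Let $V$ be the vertex set and let $\Sigma$ be the set of orbits of arrows.
Each path has a label, a word in $\Sigma$, and we call the words arising in this way \emph{composable}.
As the action is free, a nonempty composable word determines its path up to translation.
For each orbit of forbidden paths take a rule $\ell \to r$, where $\ell$ is its label and $r$ labels a shorter path with the same source and target.

Applying a rule to the label of a path gives the label of a path with the same source and target.
By Definition~\ref{def scheme}\eqref{scheme unique}, a composable word can therefore be rewritten to only one irreducible word.
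A word formed by two overlapping or nested left-hand sides is composable, so the system is Church--Rosser.

Let $M$ be the monoid it presents.
The value in $M$ of the label of a path depends only on the source and target, so closed paths have value $1$.
Every arrow lies on a closed path, so $M$ is a group.
A homomorphism from $M$ to a group $H$ is a function $\Sigma \to H$ for which the value of a path depends only on its source and target.
This is the same as a functor $\gpd(V,G) \to H$.
Thus $M \cong U(\red\gpd(V,G))$, and Lemma~\ref{lem universal} applies.
\end{proof}

Simulating weights by lengths is a familiar device in rewriting.
For groupoids it can be done without changing the vertex group, provided we add rules making the new letters invertible.

\begin{proposition}\label{prop subdivide}
If $G$ has a rewriting scheme, then it has one in which all arrows have weight one.
\end{proposition}
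\begin{proof}
Subdivide each arrow of weight $w$ into $w$ arrows of weight one.
The action on vertices remains free.
We forbid the subdivisions of the forbidden paths.
In addition, for each new vertex $x$, lying on an old arrow $e$, we forbid the following closed path $\lambda_x$: go from $x$ to the target of $e$, return to the source of $e$ along the irreducible path, and continue along $e$ to $x$.
Condition \eqref{scheme lighter} is clear.

A path from $x$ to $y$ that meets an old vertex consists of a terminal piece of an old arrow, then an old path, and then an initial piece of an old arrow.
The two pieces are determined by $x$ and $y$, a piece being empty when the corresponding vertex is old.
So at most one path of this kind is irreducible.
Any other path from $x$ to $y$ stays in the interior of a single old arrow.
There is at most one of these, and if there is one then the only candidate of the first kind begins with $\lambda_x$.
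This proves \eqref{scheme unique}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor D}]
Consider the group
\[
 G = S_3 \ast_{\ZZ/2} S_3 = \langle c,x,y \mid c^2 = x^2 = y^2 = 1,\ xcx = cxc,\ ycy = cyc \rangle.
\]
In its directed Cayley graph, give $c$ weight one and give $x$ and $y$ weight two.
Forbid the paths labeled $cc$, $xx$, $yy$, $xcx$, and $ycy$.
The irreducible paths are those labeled
\[
 c^{\epsilon_0} z_1 c^{\epsilon_1} z_2 \cdots z_n c^{\epsilon_n},
\]
where $\epsilon_i \in \{0,1\}$ and the $z_i$ alternate between $x$ and $y$.
Since $\{1,x,cx\}$ and $\{1,y,cy\}$ are left transversals for $\langle c \rangle$ in the two factors, these are the normal forms for the amalgam.
So we have a rewriting scheme.

Subdividing $x$ as $ab$ and $y$ as $de$ introduces two new orbits of vertices, and the new forbidden paths are labeled $baba$ and $eded$.
By Proposition~\ref{prop reduce}, the seven rules in the statement form a Church--Rosser system presenting $G \ast F_2$.

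A plain group acts on a tree with finite vertex stabilizers and trivial edge stabilizers.
Two of its finite subgroups with nontrivial intersection fix the same vertex, and so generate a finite subgroup.
This fails for the two copies of $S_3$ in $G \ast F_2$.
\end{proof}

\begin{warning}
It matters that a subdivided arrow can be traversed in one direction only.
Here the inverse of $a$ is represented by $bab$, and by Theorem~\ref{thm A} no Church--Rosser system for this group is inverse-closed.
\end{warning}

\subsection{Virtually free groups}
For the rest of the paper, $G$ is an infinite, finitely generated, virtually free group with no subgroup $\ZZ \times \ZZ/p$.
By \cite{KPS}, it acts on a locally finite tree $T$ with finite stabilizers and finite quotient.
We now use $d$ and $[-,-]$ for distances and geodesics in $T$.

\begin{lemma}\label{lem acylindrical}
There is a $k \geq 2$ such that no nonidentity element of $G$ fixes more than $k$ vertices of $T$.
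\end{lemma}
\begin{proof}
Suppose $g \neq 1$ fixes a vertex.
Then $g$ has finite order, so by hypothesis its centralizer has no element of infinite order.
Being virtually free, this centralizer is finite.
There are finitely many $G$-orbits of pairs $(v,h)$ with $hv = v$.
Hence the centralizer of $g$ has finitely many orbits on the vertices fixed by $g$, and so $g$ fixes finitely many vertices.
For the same reason, there are finitely many conjugacy classes of such $g$.
\end{proof}

Fix such a $k$.
A \emph{segment} is a non-backtracking walk $\sigma = (\sigma_0, \dots, \sigma_k)$ in $T$.
The group $G$ acts freely on segments, with finitely many orbits, and these will be the vertices of our scheme.
We begin with two kinds of arrows $\sigma \to \tau$, the first as in a de Bruijn graph.
\begin{itemize}
\item There is a \emph{shift}, of weight $1$, if $\tau_i = \sigma_{i+1}$ for $0 \leq i < k$.
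\item There is a \emph{turn}, of weight $k$, if $\tau_0 = \sigma_k$ and $\tau_1 = \sigma_{k-1}$.
\end{itemize}
A path of shifts and turns is \emph{straight} if turns occur only as its first or last arrow, and it is not a closed path consisting of two turns.
Write $\delta(\sigma,\tau) = d(\sigma_k,\tau_0)$.

\begin{lemma}\label{lem straight}
There is at most one straight path from $\sigma$ to $\tau$, and its weight is at most $k + \delta(\sigma,\tau)$.
There is one whenever $\delta(\sigma,\tau) = 0$ or $\delta(\sigma,\tau) \geq k$.
\end{lemma}
\begin{proof}
A path of shifts and turns from $\sigma$ to $\tau$ of weight $w$ sweeps out a walk in $T$ of length $k + w$, beginning with $\sigma$ and ending with $\tau$.
This walk backtracks exactly at the turns, and so determines the path.
Consider the walk $W = \sigma\,[\sigma_k,\tau_0]\,\tau$, which can backtrack only at the ends of its middle part.

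A straight path of weight $w \geq k$ must sweep out $W$, so $w = k + \delta(\sigma,\tau)$.
A straight path of weight $w < k$ consists of shifts, so $\tau_0 = \sigma_w$, and the path is determined by $\sigma$ and $\tau$.
In the latter situation $W$ backtracks at two places which are $k - w$ steps apart.
Turns are at least $k$ steps apart, so $W$ is swept out only if $w = 0$, and then by a closed path of two turns.
This proves the first statement.

If $\delta(\sigma,\tau) = 0$ or $\delta(\sigma,\tau) \geq k$, then distinct backtracks of $W$ are at least $k$ steps apart.
So $W$ is swept out by a path with turns only at its ends.
This path is straight if $\sigma \neq \tau$, and otherwise we use the empty path.
\end{proof}

Whenever there is no straight path from $\sigma$ to $\tau$, add a third kind of arrow $\sigma \to \tau$, a \emph{jump} of weight $2k$.
This happens only when $\delta(\sigma,\tau) < k$, so there are finitely many orbits of arrows.
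We forbid
\begin{enumerate}[label=(\alph*), ref=\alph*]
\item closed paths consisting of two turns,\label{forbid closed}
\item paths of two arrows, at least one of which is a jump, and\label{forbid jump}
\item paths of three arrows, none a jump, whose middle arrow is a turn.\label{forbid turn}
\end{enumerate}

\begin{proposition}\label{prop scheme}
These data form a rewriting scheme for $G$.
\end{proposition}
\begin{proof}
The irreducible paths are the straight paths and the single jumps.
By Lemma~\ref{lem straight} there is exactly one of these from $\sigma$ to $\tau$, and its weight is at most
\begin{equation}\label{eq bound}
 k + \max\{k, \delta(\sigma,\tau)\}.
\end{equation}
We must show that any forbidden path from $\sigma$ to $\tau$ is heavier than this irreducible path.
For type \eqref{forbid closed} this is clear.

Notice that an arrow of weight $w$ moves the first vertex of a segment by at most $w$, and likewise the last.
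If a path of type \eqref{forbid jump} consists of a jump and an arrow of weight $w$, in either order, then $\delta(\sigma,\tau) \leq k - 1 + w$.
So \eqref{eq bound} is less than the weight $2k + w$ of the path.

Finally, let $\sigma \to \alpha \to \beta \to \tau$ have type \eqref{forbid turn}, with weights $w$, $k$, and $w'$, where $w,w' \in \{1,k\}$.
Then $\sigma_k = \alpha_{k-w}$ and $\tau_0 = \beta_{w'}$.
Since $\alpha_{k-1} = \beta_1$, we have $\delta(\sigma,\tau) \leq w + w' - 2$.
If $w = w' = 1$, then Lemma~\ref{lem straight} gives a straight path of weight at most $k$.
Otherwise $w + w' > k$, and \eqref{eq bound} is less than $k + w + w'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm C}]
A group presented by a Church--Rosser system is virtually free \cite{Diekert}, and its finitely generated abelian subgroups are finite or infinite cyclic \cite{MO88}.
Both properties pass to subgroups, so the first condition implies the second.

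Conversely, suppose $G$ satisfies the second condition.
If $G$ is finite, then its multiplication table is a Church--Rosser system.
If $G$ is infinite, then it has a rewriting scheme by Proposition~\ref{prop scheme}, and we conclude by Propositions~\ref{prop subdivide} and~\ref{prop reduce}.
\end{proof}

\end{document}
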